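\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\sym}[1]{\langle #1\rangle}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\opt}{opt}

\title{The Sum-of-Squares Threshold for Strongly Refuting\\ Random and Semirandom CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Raghavendra, Rao and Schramm showed that degree-$d$ sum-of-squares strongly refutes random $k$-XOR with $\widetilde O(n^{k/2}/d^{k/2-1})$ clauses. The logarithmic factors were recently removed for uniformly random instances. They have remained in the semirandom model, where only the signs are random, and in the sum-of-squares lower bound.

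We remove them from both. For every $k$, every hypergraph, every degree $30k\le d\le n$ and every $\eps>0$, we show that $O_k(\eps^{-2}n^{k/2}/d^{k/2-1})$ randomly signed clauses suffice to certify value at most $\frac12+\eps$. For odd $k$ this also improves the dependence on $\eps$ from $\eps^{-4}$ to $\eps^{-2}$, answering a question of Hsieh, Kothari and Mohanty. The result extends to all Boolean CSPs. Conversely, we show that degree $d$ cannot refute random $k$-XOR with $c_kn^{k/2}/d^{k/2-1}$ clauses. Thus the degree needed to refute a random instance of density $\Delta$ is $\Theta(n/\Delta^{2/(k-2)})$, and the semirandom bound is optimal in $n$, $d$ and $\eps$ simultaneously.
\end{abstract}

\section{Introduction}

A constraint satisfaction problem (CSP) with many random constraints is far from satisfiable, but certifying this appears to be hard. The basic example is $k$-XOR. An instance $\Phi$ consists of $m$ equations $x_{e_i}=\sigma_i$ over $x\in\{\pm1\}^n$, where $e_i$ is a $k$-subset of $[n]$ and $x_S=\prod_{v\in S}x_v$. The fraction of equations satisfied by $x$ is
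\[
P_\Phi(x)=\frac12+\frac1{2m}\sum_{i=1}^m\sigma_ix_{e_i},
\]
and $\opt(\Phi)$ is its maximum. \emph{Strong refutation} is the task of certifying that $\opt(\Phi)\le\frac12+\eps$.

We consider two models. In both, the signs $\sigma_i$ are independent and uniform. In a \emph{random} instance the supports $e_i$ are also independent and uniform. In a \emph{semirandom} instance \cite{Fei07} they are arbitrary, and may repeat.

\paragraph{Sum-of-squares refutations.}
For a polynomial $f$ on $\{\pm1\}^n$ and an even integer $d$, let $\|f\|_d$ be the least $c$ such that $c-f$ and $c+f$ are both sums of squares of polynomials of degree at most $d/2$. This is the bound on $|f|$ certified by the degree-$d$ sum-of-squares (SoS) relaxation, a semidefinite program of size $(en/d)^{O(d)}$. Put
\[
m_d=\frac{n^{k/2}}{d^{k/2-1}}.
\]
Raghavendra, Rao and Schramm \cite{RRS17} proved that $m_d\cdot\mathrm{polylog}\,n$ random clauses can be strongly refuted in degree $O(d)$. Since $d$ is in the exponent of the running time, the polylogarithm costs a superpolynomial factor in time. Schmidhuber and Hastings \cite{SH26a} removed it for random instances when $d\le n^{1-\Omega(1)}$. For semirandom instances, the best bounds are $O(\eps^{-2}m_d\log n)$ clauses for even $k$ and $O(\eps^{-4}m_d\log n)$ for odd $k$ \cite{HKM23}. Our main result has none of these losses or restrictions.

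\begin{theorem}\label{thm:main}
For every $k\ge2$ there is a constant $C_k$ with the following property. Let $30k\le d\le n$, let $e_1,\dots,e_m\subseteq[n]$ be any sets of size at most $k$, and let $a\in\R^m$. Then for independent uniform signs $\sigma_i$,
\begin{equation}\label{eq:main}
\E\Big\|\sum_{i=1}^m a_i\sigma_ix_{e_i}\Big\|_d\le C_k\sqrt{m_d}\,\|a\|_2 .
\end{equation}
In particular, let $\eps>0$ and let $\Phi$ be a semirandom instance with $m\ge C_k^2m_d/\eps^2$ clauses. With probability at least $1-e^{-\eps^2m/2}$, degree-$d$ SoS certifies that $\opt(\Phi)\le\frac12+\eps$.
\end{theorem}

The second statement follows from the first by the bounded differences inequality. The known SoS lower bounds \cite{Gri01,Sch08,KMOW17} miss this curve by a logarithmic factor in the degree. We close that gap too.

\begin{theorem}\label{thm:lower}
For every $k\ge3$ there is $c_k>0$ with the following property. Let $k\le d\le c_kn$ and $m\le c_km_d$, and let $e_1,\dots,e_m$ be independent uniform $k$-subsets of $[n]$. With probability at least $1-1/d$, for every choice of signs the degree-$d$ SoS relaxation of $\Phi$ has value $1$.
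\end{theorem}

\begin{corollary}\label{cor:tight}
Fix $k\ge3$.
\begin{enumerate}
\item Fix $\eps\in(0,\frac12)$, and let $\Delta=m/n$ satisfy $C_{k,\eps}\le\Delta=o(n^{k/2-1})$. With high probability, the least degree at which SoS certifies $\opt(\Phi)\le\frac12+\eps$ for a random instance is $\Theta_{k,\eps}(n/\Delta^{2/(k-2)})$.
\item For all $m$ and $30k\le d\le n$, the maximum of $\E\|\sum_{i\le m}\sigma_ix_{e_i}\|_d$ over $k$-subsets $e_1,\dots,e_m$ is $\Theta_k(\min\{m,\sqrt{m\,m_d}\})$.
\end{enumerate}
\end{corollary}

Theorem~\ref{thm:main} extends to any model with independent constraints. This covers random, semirandom and smoothed instances of every Boolean predicate.

\begin{theorem}\label{thm:csp}
Let $P_1,\dots,P_m:\{\pm1\}^n\to[0,1]$ be independent random functions, each depending on at most $k\ge2$ coordinates, and let $30k\le d\le n$. If $m\ge C_k'm_d/\eps^2$, then with probability at least $1-e^{-\eps^2m/2}$,
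\[
\Big\|\frac1m\sum_{i=1}^m(P_i-\E P_i)\Big\|_d\le\eps .
\]
\end{theorem}

\begin{remark}
Our certificates are found by semidefinite programming. Unlike \cite{RRS17,SH26a}, we do not give an algorithm that only computes an eigenvalue. Also, the hard instances for $m\gg m_d$ in Corollary~\ref{cor:tight}(2) have repeated supports. For uniformly random supports we prove a matching lower bound only at constant $\eps$.
\end{remark}

\paragraph{Techniques.}
Earlier proofs bound the norm of a random matrix of dimension $N\approx\binom nd$, and matrix concentration charges $\log N$ where we can afford only $d$. We instead reveal the signs gradually and track the \emph{log-determinant} of the conditional moment matrix of an optimal SoS solution. After adding noise to the solution, this potential has range $O(d)$ per dimension. It weights all eigenvectors equally, whereas the objective value is carried by the large eigenvalues. To bridge the two, we reweight the solution so that its objective stays large against any bounded sum-of-squares multiplier, and we use as multiplier the quadratic form of the inverse moment matrix.

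For the lower bound, expansion alone loses a logarithm. We show that every set of clauses arising in a low-width derivation has small balanced separators, and take a union bound over those sets only.

\subsection{Related work}
Polynomial-time strong refutation with $\widetilde O(n^{k/2})$ random clauses is due to \cite{CGL07,AOW15,BM16}, and d'Orsi and Trevisan \cite{dOT23} removed the logarithm for odd $k$. The trade-off of \cite{RRS17} was simplified for even $k$ by Wein, El Alaoui and Moore \cite{WEM19} using Kikuchi matrices. Semirandom instances were treated by Abascal, Guruswami and Kothari \cite{AGK21} in polynomial time, and by Guruswami, Kothari and Manohar \cite{GKM22} along the whole curve. Hsieh, Kothari and Mohanty \cite{HKM23} reduced the loss to one logarithm, and asked in their Remark~4.2 for the dependence $\eps^{-2}$ at odd arity.

The closest work is \cite{SH26a}. It refutes $C_{k,\delta}\,m_d/\eps^2$ clauses with uniformly random supports when $d\log n\le n^{1-\delta}$, and for odd $k$ it requires $d/n=O(\eps^{12})$. Its lower bounds are for low-degree statistics, and it leaves the matching SoS lower bound open. The best previous SoS lower bound gives degree $\Omega(n/(\Delta^{2/(k-2)}\log\Delta))$ \cite{KMOW17}.

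Several ideas below come from earlier work. Christiano \cite{Chr14} used the log-determinant in place of the von Neumann entropy to remove a logarithm from regret bounds for degree-two relaxations. The dimension-counting proofs of the hypergraph Moore bound \cite{BKNPW26,SH26b}, which concerns even covers rather than strong refutation, suggested weighting all directions equally. Our shift operators are those of the Kikuchi matrix \cite{WEM19}. Reweighting by a power of a polynomial is as in \cite{BKS17}, and the Cauchy--Schwarz step for odd $k$ is as in \cite{CGL07,AOW15,BM16}. The lower bound uses the pseudoexpectation of Grigoriev and Schoenebeck \cite{Gri01,Sch08}, and the separator argument is in the spirit of branch-width \cite{RS91,AR02}.

\subsection{Organization}
Section~\ref{sec:even} develops the method and proves Theorem~\ref{thm:main} for even $k$. Section~\ref{sec:odd} treats odd $k$, and Section~\ref{sec:csp} treats general CSPs. Section~\ref{sec:lower}, which can be read independently, proves the lower bound.

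\subsection{Preliminaries}
Polynomials are functions on $\{\pm1\}^n$, and $d$ is always even. The symbols $\lesssim$ and $C$ hide constants depending only on $k$. We write $\oplus$ for symmetric difference.

A linear functional $L$ on polynomials of degree at most $d$ is \emph{positive} if $L[p^2]\ge0$ whenever $\deg p\le d/2$. Such an $L$ satisfies Cauchy--Schwarz, and $|L[x_S]|\le L[1]$. It is a \emph{pseudoexpectation} if also $L[1]=1$. By duality, $\|f\|_d=\max|L[f]|$ over pseudoexpectations of degree $d$. A nonnegative univariate polynomial is a sum of squares. So, degree permitting, a univariate inequality may be applied to a polynomial inside $L$, even after multiplying by a sum of squares.

For $X\succ0$ put $\|A\|_X=\|X^{1/2}AX^{1/2}\|_F$. If $Y\preceq cX$ then $\|A\|_Y\le c\|A\|_X$. Multiplying a block row by a block column gives
\begin{equation}\label{eq:rowcol}
\Big\|\sum_iA_iA_i'\Big\|_F^2\le\Big\|\sum_iA_iA_i^\top\Big\|_{\op}\sum_i\|A_i'\|_F^2 .
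\end{equation}
We use two more classical facts.

\begin{fact}[Oppenheim's inequality {\cite[\S7.8]{HJ13}}]\label{fact:opp}
If $K,M\succeq0$, their entrywise product satisfies $\det(K\circ M)\ge\det K\cdot\prod_SM_{SS}$.
\end{fact}

\begin{fact}[Gaussian divergence identity {\cite[\S1.3]{Nua06}}]\label{fact:div}
Let $y$ be a standard Gaussian vector, and let $V_i(y)$ be bounded smooth functions with bounded derivatives and values in a Euclidean space. Then
\[
\E\Big\|\sum_i(y_iV_i-\partial_iV_i)\Big\|^2=\sum_i\E\|V_i\|^2+\sum_{i,j}\E\langle\partial_iV_j,\partial_jV_i\rangle\le\sum_i\E\|V_i\|^2+\sum_{i,j}\E\|\partial_iV_j\|^2 .
\]
\end{fact}

\section{Main Ideas: Proof for Even $k$}\label{sec:even}

Everything before Section~\ref{sec:evenend} applies to both parities. Set
\[
h=\lfloor k/2\rfloor,\qquad\ell=\lfloor d/30k\rfloor,\qquad\nu=n/\ell,\qquad r=8\ell,\qquad\gamma=e^{-4\ell},
\]
and note that $2^{-r}\le\gamma/4$. Let $b\in\R^m$ be a standard Gaussian vector and let $f_b=\sum_ia_ib_ix_{e_i}$. By Jensen's inequality, the left side of \eqref{eq:main} is at most $\sqrt{\pi/2}\,\E\|f_b\|_d$. The map $b\mapsto\|f_b\|_d$ is $\|a\|_2$-Lipschitz, so by the Gaussian Poincar\'e inequality its mean and median differ by at most $\|a\|_2$. Let $2\mu$ be a median of $\|f_b\|_d$. We may assume $\mu>0$, and it suffices to prove
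\begin{equation}\label{eq:goal}
\mu^2\lesssim\ell\nu^{k/2}\|a\|_2^2 .
\end{equation}

\subsection{Noisy moment matrices}

A matrix has \emph{level} $j$ if its rows and columns are indexed by the subsets of $[n]$ of size at most $j$. Let $N_j$ be the number of these subsets and let $N=N_\ell$. For $j\ge\ell$ we have $N_{j+1}\le(1+n/\ell)N_j\le2\nu N_j$.

For a level-$j$ matrix $A$ and a functional $L$, define a polynomial and a matrix by
\[
\sym A=\sum_{S,T}A_{ST}\,2^{-|S\oplus T|}x_{S\oplus T},\qquad M_j(L)_{ST}=2^{-|S\oplus T|}L[x_{S\oplus T}].
\]
Thus $L\sym A=\Tr(M_j(L)A)$ and $\sym I=N_j$. Let $z\in\{\pm1\}^n$ have independent coordinates of mean $\frac12$, and let $\phi(x)=(x_S)_{|S|\le j}$. Then
\begin{equation}\label{eq:noise}
\sym A=\E_z\,\phi(xz)^\top A\,\phi(xz),\qquad M_j(L)=\E_z\,L\big[\phi(xz)\phi(xz)^\top\big].
\end{equation}
So $\sym A$ is a sum of squares if $A\succeq0$, and $M_j(L)\succeq0$ if $L$ is positive.

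For $|S|\le h$, let $\Pi_S$ be the linear map from level $j$ to level $j+h$ that sends the basis vector $T$ to the basis vector $T\oplus S$. For each $e$ with $|e|\le2h$, fix a partition $e=e^+\sqcup e^-$ with $|e^\pm|\le h$. Let $\Sigma_J$ be the diagonal matrix with entries $(-1)^{|S\cap J|}$, and define
\[
A^{[e]}=\sum_{J\subseteq e}(5/4)^{|e\setminus J|}(3/4)^{|J|}\,\Sigma_JA\Sigma_J,\qquad\Lambda_eA=\Pi_{e^+}A^{[e]}\Pi_{e^-}^\top .
\]
The map $\Lambda_e$ represents multiplication by $x_e$, and it costs only a constant factor in norm.

\begin{lemma}\label{lem:shift}
Let $L$ be positive and $X_j=M_j(L)+\gamma I$. For $|S|\le h$, $|e|\le2h$ and $A$ of level $j$:
\begin{enumerate}
\item $\Pi_S^\top X_{j+h}\Pi_S=X_j$ and $\sym{\Pi_SA\Pi_S^\top}=\sym A$;
\item $\sym{\Lambda_eA}=x_e\sym A$;
\item $\|\Lambda_eA\|_{X_{j+h}}\lesssim\|A\|_{X_j}$, and $0\preceq(X_j^{-1})^{[e]}\preceq CX_j^{-1}$.
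\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because shifting $T$ and $T'$ by $S$ preserves $T\oplus T'$. For (2), let $U=T\oplus T'$. The $(T,T')$ entry of $A^{[e]}$ is $A_{TT'}2^{|e\setminus U|-|e\cap U|}=A_{TT'}2^{|U\oplus e|-|U|}$. It therefore contributes $A_{TT'}2^{-|U|}x_Ux_e$ to $\sym{\Lambda_eA}$.

For (3), flipping the coordinates in $J$ changes the probability of $z$ by a factor of at most $3^{|J|}$. By \eqref{eq:noise}, $\Sigma_JX_j\Sigma_J\preceq3^{|J|}X_j$. Hence $\|\Sigma_JA\Sigma_J\|_{X_j}\le3^{|J|}\|A\|_{X_j}$. Conjugating by $\Sigma_J$ and inverting also gives $\Sigma_JX_j^{-1}\Sigma_J\preceq3^{|J|}X_j^{-1}$. Finally, $\|\Lambda_eA\|_{X_{j+h}}=\|A^{[e]}\|_{X_j}$ by (1).
\end{proof}

\subsection{A multiplier that sees the objective}

Let $\mathcal E$ be the event $\|f_b\|_d\ge2\mu$, so that $\Pr[\mathcal E]\ge\frac12$. For $b\in\mathcal E$, measurably choose a degree-$d$ pseudoexpectation $L^0_b$ with $|L_b^0[f_b]|\ge2\mu$. Define
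\[
L_b[p]=\frac{L_b^0[f_b^r(f_b^2+\mu^2)\,p]}{\zeta_b},\qquad L'_b[p]=\frac{L_b^0[2\mu f_b^{r+1}p]}{\zeta_b},\qquad\zeta_b=L_b^0[f_b^r(f_b^2+\mu^2)].
\]
Since $t^{r+2}$ lies above its tangent lines, $\zeta_b\ge(2\mu)^{r+2}$. For $b\notin\mathcal E$ set $L_b=L_b'=0$. The functionals $L_b\pm L_b'$ have weights $f_b^r(f_b\pm\mu)^2$, so they are positive in degree $20k\ell\le d-k(r+2)$. So is $L_b$. Every polynomial to which we apply them has degree at most $2\ell+2kr\le20k\ell$.

We now reveal part of $b$. Let $t\in[\frac14,\frac12]$ be a parameter, to be chosen in Lemma~\ref{lem:budget}. Put $\alpha=e^{-t}$ and $\beta=\sqrt{1-\alpha^2}$; both lie in $[0.6,0.8]$. For independent standard Gaussian vectors $y,w$, write
\[
b=\alpha y+\beta w,\qquad b'=\beta y-\alpha w .
\]
Then $b'$ is a standard Gaussian vector independent of $b$, and $y=\alpha b+\beta b'$, $w=\beta b-\alpha b'$. Define the following functions of $y$:
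\[
X_j=M_j(\E_wL_b)+\gamma I,\qquad Q=X_\ell^{-1},\qquad q=\sym Q/N .
\]
The polynomial $q$ is a regularized Christoffel function. Since $0\preceq Q\preceq\gamma^{-1}I$, both $q$ and $\gamma^{-1}-q$ are sums of squares. From here on we drop the subscript of $L_b$ and $L_b'$.

\begin{lemma}\label{lem:signal}
We have $\frac18\le\E L[q]\le1$ and $\E L'[f_bq]\ge\mu/16$.
\end{lemma}
\begin{proof}
Fix $y$, and let $M=M_\ell(\E_wL)$ and $\eta=\Pr[\mathcal E\mid y]>0$. Then $\E_wL[q]=\frac1N\Tr M(M+\gamma I)^{-1}\le1$.

The matrix $M/\eta$ is the entrywise product of $K=(\E z_Sz_T)_{S,T}$ and a positive semidefinite matrix with unit diagonal. Write $z_v=\frac12+\frac{\sqrt3}2\chi_v$, where $\chi_v$ has mean $0$ and variance $1$. The expansion of the $z_S$ in the orthonormal functions $\chi_T$ is triangular, so $\det K=\prod_S(3/4)^{|S|}\ge e^{-\ell N}$. By Fact~\ref{fact:opp}, the eigenvalues $\lambda$ of $M/\eta$ satisfy $\sum\log\lambda\ge-\ell N$. They sum to $N$, so $\sum_{\lambda<1}\log(1/\lambda)\le2\ell N$. Hence at least half of them are at least $\gamma$. Each of these contributes $\eta\lambda/(\eta\lambda+\gamma)\ge\eta/2$ to the trace. Thus $\E_wL[q]\ge\eta/4$, and $\E L[q]\ge\frac18$.

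For the last claim, note that $u^r(u^2-\mu^2)\ge-\mu^{r+2}$ for all real $u$. So for $b\in\mathcal E$,
\[
L'[f_bq]-\mu L[q]=\frac\mu{\zeta_b}L^0_b\big[f_b^r(f_b^2-\mu^2)q\big]\ge-\frac{\mu^{r+3}}{\gamma\zeta_b}\ge-\frac\mu{16}.
\]
Outside $\mathcal E$ the left side is $0$. Now take expectations.
\end{proof}

The multiplier depends on $b'$, but it is too flat to correlate much with it.

\begin{lemma}\label{lem:indep}
Let $\mathcal U$ be a partition of $[m]$ with $\sum_{i\in u}a_i^2\le1$ for each $u\in\mathcal U$. Let $g_u(b')=\sum_{i\in u}a_ib_i'x_{S_i}$, where $|S_i|\le k$, and let $F=\sum_ug_u(b')^2$. Then $\E L[qF]\lesssim|\mathcal U|+\ell$.
\end{lemma}
\begin{proof}
For fixed $x$, the $g_u(b')$ are independent centered Gaussians whose variances are at most $1$ and do not depend on $x$. So $\E_{b'}F^r$ is a constant polynomial, and it is at most $(\theta/2)^r$ for $\theta=2(|\mathcal U|+2r)$. Use $F\le\theta+\theta^{1-r}F^r$, then $L[qF^r]\le\gamma^{-1}L[F^r]$, and then the independence of $b$ and $b'$. This gives $\E L[qF]\le\theta+\theta\,2^{-r}/\gamma\le2\theta$.
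\end{proof}

\subsection{The log-determinant budget}

Each $X_j$ is the Gaussian smoothing of a bounded function, and $X_j\succeq\gamma I$. So $X_j$ and its inverse are smooth in $y$, with bounded derivatives of all orders. Write $\partial_i=\partial/\partial y_i$ and
\[
H_i^{(j)}=X_j^{-1/2}(\partial_iX_j)X_j^{-1/2}.
\]

\begin{lemma}\label{lem:budget}
There is $t\in[\frac14,\frac12]$ such that for each $j\in\{\ell,\ell+h,\ell+2h\}$,
\begin{equation}\label{eq:fisher}
\E\sum_i\|H_i^{(j)}\|_F^2\lesssim\ell\nu^{j-\ell}N .
\end{equation}
Moreover, for any level-$j$ matrices $A_i$ depending only on $y$,
\begin{equation}\label{eq:ibp}
\Big|\E\sum_iw_i\,L\sym{A_i}\Big|^2\lesssim\ell\nu^{j-\ell}N\cdot\E\sum_i\|A_i\|_{X_j}^2 ,
\end{equation}
and the same bound holds with $L'$ in place of $L$.
\end{lemma}
\begin{proof}
As a function of $t$, the matrix $X=X_j$ evolves by the Ornstein--Uhlenbeck semigroup: $\frac{d}{dt}X=\sum_i(\partial_i^2-y_i\partial_i)X$. Gaussian integration by parts gives
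\[
\frac{d}{dt}\E\log\det X=\E\Tr\Big(X^{-1}\frac{d}{dt}X\Big)=\E\sum_i\Tr\big(X^{-1}(\partial_iX)X^{-1}(\partial_iX)\big)=\E\sum_i\|H_i^{(j)}\|_F^2 .
\]
The diagonal entries of $X$ are at most $3$, so $-4\ell N_j\le\log\det X\le N_j\log3$. Hence the right side has average $O(\ell N_j)$ over $t\in[\frac14,\frac12]$. The same applies to $X_j'=M_j(\E_w(L+L'))+\gamma I$. By Markov's inequality, one value of $t$ is good for all six matrices. This proves \eqref{eq:fisher}.

Integration by parts also gives $\E_w[w_iM_j(L)]=(\beta/\alpha)\partial_iX_j$. Therefore
\[
\big|\E_w\,w_iL\sym{A_i}\big|=\frac\beta\alpha\,\big|\Tr((\partial_iX_j)A_i)\big|\le\frac43\|H_i^{(j)}\|_F\|A_i\|_{X_j},
\]
and \eqref{eq:ibp} follows by Cauchy--Schwarz. The same argument applies to $L+L'$, since $X'_j\preceq2X_j$. Subtracting gives the bound for $L'$.
\end{proof}

\subsection{Even $k$-XOR}\label{sec:evenend}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $k=2h$]
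Normalize $\|a\|_2=1$. Since $\beta f_b=f_w+\alpha f_{b'}$, Lemma~\ref{lem:signal} gives
\[
\mu\lesssim|\E L'[f_wq]|+|\E L'[f_{b'}q]| .
\]
Write $L'$ as half the difference of the positive functionals $L\pm L'$, and apply Cauchy--Schwarz to each. For any polynomial $p$ of degree at most $k$, possibly random, this gives
\begin{equation}\label{eq:cs}
|\E L'[pq]|^2\le\E L[q]\cdot\E L[p^2q]\le\E L[p^2q].
\end{equation}
So the second term is $O(\sqrt\ell)$, by Lemma~\ref{lem:indep} with a single part.

For the first term, Lemma~\ref{lem:shift} gives $f_wq=\frac1N\sum_iw_i\sym{a_i\Lambda_{e_i}Q}$ and $\|\Lambda_{e_i}Q\|^2_{X_{\ell+h}}\lesssim\|Q\|^2_{X_\ell}=N$. By \eqref{eq:ibp}, $|\E L'[f_wq]|^2\lesssim N^{-2}\cdot\ell\nu^hN\cdot N=\ell\nu^h$. This proves \eqref{eq:goal}.
\end{proof}

\section{Refuting Odd $k$-XOR Instances}\label{sec:odd}

Let $k=2h+1\ge3$. Supports of size less than $k$ are covered by the even case and the triangle inequality, so assume that every $|e_i|=k$. Normalize $\|a\|_2^2=n$.

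Assign each clause to one of its variables, and let $\omega_v$ be the sum of $a_i^2$ over the clauses assigned to $v$. Replace each such clause by $\lceil\omega_v\rceil$ copies with coefficient $a_i/\sqrt{\lceil\omega_v\rceil}$ and independent Gaussians. This does not change the law of $f_b$. Form $\lceil\omega_v\rceil$ groups, each containing one copy of every clause assigned to $v$. After renumbering, we have a partition $\mathcal U$ of the clauses into at most $2n$ groups, with
\[
f_b=\sum_{u\in\mathcal U}x_{v(u)}\,g_u(b),\qquad g_u(b)=\sum_{i\in u}a_ib_ix_{\bar e_i},\qquad\sum_{i\in u}a_i^2\le1,\qquad|\bar e_i|=2h .
\]
Apply the construction of Section~\ref{sec:even} to this $f_b$. For $\xi,\xi'$ among $b,b',y,w$, define the positive semidefinite bilinear form
\[
[\xi,\xi']=\E\sum_uL\big[q\,g_u(\xi)g_u(\xi')\big].
\]
The polynomial $|\mathcal U|\sum_ug_u(b)^2-f_b^2$ is a sum of squares. So Lemma~\ref{lem:signal} and \eqref{eq:cs} give $\mu^2\lesssim n\,[b,b]$. With $B=\nu^{h-1/2}$, the goal \eqref{eq:goal} therefore follows from
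\begin{equation}\label{eq:oddgoal}
[b,b]\lesssim nB .
\end{equation}

We will bound $[y,w]$ by applying \eqref{eq:ibp} to a matrix that represents $q\,g_u(y)$. The difficulty is that the terms of this matrix may add up coherently in the norm $\|\cdot\|_X$, because $X$ depends on $y$. This can only happen in directions shared by many clauses of the group. We filter out those directions and bound their contribution separately.

\subsection{The filtered matrix}

Write $X=X_{\ell+h}$ and $\Pi_i^\pm=\Pi_{\bar e_i^\pm}$. For a group $u$, which we often omit from the notation, define
\[
G=\sum_{i\in u}a_iy_i\Lambda_{\bar e_i}Q,\qquad D=\sum_{i\in u}\sum_\pm a_i^2\,\Pi_i^\pm Q(\Pi_i^\pm)^\top .
\]
By Lemma~\ref{lem:shift}, $\sym G=Nq\,g_u(y)$ and $\sym D=2Nq\sum_{i\in u}a_i^2$. Put $\hat G=X^{1/2}GX^{1/2}$ and $\hat D=X^{1/2}DX^{1/2}$. Each $X^{1/2}\Pi_i^\pm Q^{1/2}$ is an isometry, so $0\preceq\hat D\preceq2I$. For $s>0$ let
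\[
\Gamma_s=(I+\hat D/s)^{-1},\qquad\hat G_s=\Gamma_s\hat G\,\Gamma_s .
\]

\begin{lemma}\label{lem:filter}
For every $s>0$, we have $\sum_u\E\|\hat G_{u,s}\|_F^2\lesssim nN(1+s\nu^{h-1})$.
\end{lemma}

We prove this in Section~\ref{sec:filter}. First we use it to finish the argument.

\begin{proof}[Proof of Theorem~\ref{thm:main} for odd $k$]
Let $\tau=1/B\le1$. We have $\frac{d}{ds}\Gamma_s=s^{-2}\hat D\Gamma_s^2$, and $\Gamma_s\to I$ as $s\to\infty$. Therefore
\begin{equation}\label{eq:split}
\hat G=\hat G_\tau+\hat D^{1/2}W+W'\hat D^{1/2},
\end{equation}
where
\[
W=\int_\tau^\infty\hat D^{1/2}\Gamma_s\hat G_s\,\frac{ds}{s^2},\qquad W'=\int_\tau^\infty\hat G_s\Gamma_s\hat D^{1/2}\,\frac{ds}{s^2}.
\]
Conjugating \eqref{eq:split} by $X^{-1/2}$ splits $G$ into three matrices. It thus splits $[y,w]=\frac1N\E\sum_uL[g_u(w)\sym{G_u}]$ into three terms.

\emph{The main term.} Let $G^0=X^{-1/2}\hat G_\tau X^{-1/2}$. Then $g_u(w)\sym{G^0}=\sum_{i\in u}w_i\sym{a_i\Lambda_{\bar e_i}G^0}$, and $\|\Lambda_{\bar e_i}G^0\|_{X_{\ell+2h}}\lesssim\|\hat G_\tau\|_F$. Since $\tau\nu^{h-1}\le1$, Lemma~\ref{lem:filter} gives $\sum_u\E\|\hat G_{u,\tau}\|_F^2\lesssim nN$. By \eqref{eq:ibp} at level $\ell+2h$, the main term is at most
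\[
\frac CN\big(\ell\nu^{2h}N\cdot nN\big)^{1/2}=CnB .
\]

\emph{The other two terms.} We have $\|\hat D^{1/2}\Gamma_s\|_{\op}\le\min\{\sqrt s,\sqrt2\}$. Minkowski's inequality and Lemma~\ref{lem:filter} give
\begin{align*}
\Big(\sum_u\E\|W_u\|_F^2\Big)^{1/2}&\lesssim\sqrt{nN}\int_\tau^\infty\min\{\sqrt s,1\}\big(1+\sqrt{s\nu^{h-1}}\big)\frac{ds}{s^2}\\
&\lesssim\sqrt{nN}\big(\sqrt B+\nu^{(h-1)/2}(1+\log B)\big)\lesssim\sqrt{nNB},
\end{align*}
because $1+\log B\lesssim\nu^{1/4}$. The second matrix in the splitting of $G$ is $AA'^\top$, where $A=X^{-1/2}\hat D^{1/2}$ and $A'=X^{-1/2}W^\top$. By \eqref{eq:noise} and Cauchy--Schwarz,
\[
\big|L[g_u(w)\sym{AA'^\top}]\big|\le L\big[g_u(w)^2\sym{AA^\top}\big]^{1/2}\big(L\sym{A'A'^\top}\big)^{1/2}.
\]
Here $AA^\top=D$, so the first factor is at most $(2N\,L[q\,g_u(w)^2])^{1/2}$. For the second factor, $A'$ depends only on $y$, so $\E_wL\sym{A'A'^\top}\le\Tr(XA'A'^\top)=\|W\|_F^2$. Summing over $u$ and applying Cauchy--Schwarz again, the second term is $O(\sqrt{nB\,[w,w]})$. The third term is bounded in the same way, since $\sym\cdot$ is invariant under transposition.

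We have shown that $[y,w]\lesssim nB+\sqrt{nB\,[w,w]}$. By bilinearity,
\[
[y,w]=\alpha\beta\big([b,b]-[b',b']\big)+(\beta^2-\alpha^2)[b,b'],\qquad[w,w]+[y,y]=[b,b]+[b',b'] .
\]
Lemma~\ref{lem:indep} gives $[b',b']\lesssim n$, and hence $|[b,b']|\lesssim\sqrt{n\,[b,b]}$. Altogether $[b,b]\lesssim nB+\sqrt{nB\,[b,b]}$. As $[b,b]$ is finite, \eqref{eq:oddgoal} follows.
\end{proof}

\subsection{Bounding the filtered matrix}\label{sec:filter}

\begin{proof}[Proof of Lemma~\ref{lem:filter}]
Fix $u$ and $s$. The indices $i,j$ range over $u$. Let
\[
Y=(X^{-1}+D/s)^{-1}=X^{1/2}\Gamma_sX^{1/2}\preceq X,
\]
and let $Y=R^\top R$ be the Cholesky factorization, with $R$ upper triangular. The matrix $R$ is smooth in $y$ with bounded derivatives. Since $\Gamma_s\preceq I$,
\[
\|\hat G_s\|_F\le\|\Gamma_s^{1/2}\hat G\,\Gamma_s^{1/2}\|_F=\|G\|_Y=\Big\|\sum_iy_iV_i\Big\|_F,\qquad\text{where }V_i=a_iR(\Lambda_{\bar e_i}Q)R^\top .
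\]
We apply Fact~\ref{fact:div} to the $V_i$.

\emph{Size of the $V_i$.} Put $U_i^\pm=R\,\Pi_i^\pm Q^{1/2}$. Then $\|U_i^\pm\|_{\op}\le1$ because $Y\preceq X$. Also $D\preceq sY^{-1}$, so
\begin{equation}\label{eq:cap}
\sum_{i,\pm}a_i^2\,U_i^\pm(U_i^\pm)^\top=RDR^\top\preceq sI .
\end{equation}
We have $V_i=a_iU_i^+T_i(U_i^-)^\top$, where $T_i=Q^{-1/2}Q^{[\bar e_i]}Q^{-1/2}$ is an $N\times N$ matrix. By Lemma~\ref{lem:shift}(3), $\|T_i\|_{\op}\lesssim1$. Hence
\begin{equation}\label{eq:V}
\sum_i\|V_i\|_F^2\lesssim N,\qquad\sum_iV_iV_i^\top\preceq CsI,\qquad\sum_iV_i^\top V_i\preceq CsI .
\end{equation}

\emph{Derivatives.} Let $K_i=(\partial_iR)R^{-1}$. It is upper triangular, so $\|K_i\|_F\le\|K_i+K_i^\top\|_F$. Using $\partial_iQ=-Q^{1/2}H_i^{(\ell)}Q^{1/2}$, we compute
\[
K_i+K_i^\top=-R\,\partial_i(Y^{-1})R^\top=RX^{-1/2}H_i^{(\ell+h)}X^{-1/2}R^\top+\frac1s\sum_{j,\pm}a_j^2\,U_j^\pm H_i^{(\ell)}(U_j^\pm)^\top .
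\]
Now $\|RX^{-1/2}\|_{\op}\le1$. By \eqref{eq:rowcol} and \eqref{eq:cap}, the last sum has squared Frobenius norm at most $2s\|H_i^{(\ell)}\|_F^2$. Therefore
\begin{equation}\label{eq:K}
s\|K_i\|_F^2\lesssim\delta_i,\qquad\text{where }\delta_i=s\|H_i^{(\ell+h)}\|_F^2+\|H_i^{(\ell)}\|_F^2 .
\end{equation}
Next,
\[
\partial_iV_j=K_iV_j+V_jK_i^\top+a_jR(\Lambda_{\bar e_j}\partial_iQ)R^\top .
\]
By Lemma~\ref{lem:shift}(3) and $Y\preceq X$, the last term has Frobenius norm $O(|a_j|\,\|H_i^{(\ell)}\|_F)$. With \eqref{eq:V}, \eqref{eq:K} and $\sum_ja_j^2\le1$, this gives
\[
\sum_j\|\partial_iV_j\|_F^2\lesssim\delta_i,\qquad\Big\|\sum_i\partial_iV_i\Big\|_F^2\lesssim\sum_i\delta_i .
\]
In the second bound we used \eqref{eq:rowcol} for $\sum_iV_iK_i^\top$ and for the transpose of $\sum_iK_iV_i$, and Cauchy--Schwarz for the remaining sum.

Fact~\ref{fact:div} now yields $\E\|\sum_iy_iV_i\|_F^2\lesssim N+\E\sum_{i\in u}\delta_i$. The groups are disjoint, so summing over $u$ and using \eqref{eq:fisher} gives
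\[
\sum_u\E\|\hat G_{u,s}\|_F^2\lesssim nN+s\ell\nu^hN+\ell N\lesssim nN(1+s\nu^{h-1}).\qedhere
\]
\end{proof}

\section{Strong Refutation for All CSPs}\label{sec:csp}

\begin{proof}[Proof of Theorem~\ref{thm:csp}]
By symmetrization, $\E\|\sum_i(P_i-\E P_i)\|_d\le2\,\E\|\sum_i\sigma_iP_i\|_d$, where the $\sigma_i$ are independent uniform signs. Condition on the $P_i$. Each is a sum of at most $2^k$ monomials of degree at most $k$, with coefficients in $[-1,1]$. So $\sum_i\sigma_iP_i$ is a sum of $2^k$ polynomials of the form in \eqref{eq:main}. Its expected norm is at most $2^kC_k\sqrt{m\,m_d}$, which is at most $\eps m/4$ for a suitable $C_k'$.

A nonnegative function of $k$ variables is the square of a polynomial of degree at most $k$. Applying this to $P_i$ and $1-P_i$ shows that $0\le L[P_i]\le1$ for every degree-$d$ pseudoexpectation $L$. Hence changing one $P_i$ changes $\|\sum_i(P_i-\E P_i)\|_d$ by at most $1$. The bounded differences inequality completes the proof.
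\end{proof}

For example, fix a predicate $P:\{\pm1\}^k\to\{0,1\}$ and arbitrary scopes of $k$ distinct variables. If the literal signs are uniform, then each $\E P_i$ is the constant $\E[P]$, and degree $d$ certifies $\opt\le\E[P]+\eps$. For $k$-SAT this is $1-2^{-k}+\eps$. In the smoothed model, the signs start out arbitrary and each is resampled with probability $\rho$. If $P\not\equiv1$, then $1-(\rho/2)^k-\E P_i$ is a nonnegative function of $k$ variables. So degree $d$ certifies $\opt\le1-(\rho/2)^k+\eps$.

\section{Sum-of-Squares Lower Bounds}\label{sec:lower}

In this section $k\ge3$, $\nu=n/d$, and $c=c_k$ is a sufficiently small constant, so that $\nu\ge1/c$ is large. The constants $C$ do not depend on $c$.

For a set $F$ of clauses, let $V(F)$ be the set of variables occurring in $F$, and let $\partial F$ be the set of those occurring an odd number of times. A \emph{derivation} is a sequence of subsets $F\subseteq[m]$, each with $|\partial F|\le d$. Each member must be empty, a singleton, or the symmetric difference of two earlier members. The members of derivations are called \emph{derivable}.

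\begin{lemma}[\cite{Gri01,Sch08}]\label{lem:gs}
Suppose no nonempty derivable set has $\partial F=\emptyset$. Then for all signs $\sigma$ there is a degree-$d$ pseudoexpectation $L$ with $L[x_{e_i}]=\sigma_i$ for every $i$.
\end{lemma}
\begin{proof}
Set $L[x_S]=\prod_{i\in F}\sigma_i$ if $S=\partial F$ for a derivable $F$, and $L[x_S]=0$ otherwise. Such an $F$ is unique by hypothesis. On sets of size at most $d/2$, the relation $L[x_{S\oplus T}]\ne0$ is an equivalence relation, and within a class $L[x_{S\oplus T}]=L[x_{S\oplus U}]L[x_{U\oplus T}]$. So the moment matrix is block diagonal, with positive semidefinite blocks of rank one.
\end{proof}

Call a collection $F$ of clauses \emph{separable} if every $F'\subseteq F$ with $|F'|\ge2$ has a partition $F'=A\sqcup A'$ with $|A|,|A'|\le\frac23|F'|$ and $|V(A)\cap V(A')|\le2kd$. Subsets of separable sets are separable. The next lemma says that unions of three separable sets expand. We prove it in Section~\ref{sec:count}.

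\begin{lemma}\label{lem:expand}
With probability at least $1-1/d$, both of the following hold.
\begin{enumerate}
\item No set $F$ with $1\le|F|\le d$ has $\partial F=\emptyset$.
\item Let $A_1,A_2,A_3\subseteq[m]$ be disjoint and separable, with union $U$ of size $s\in[d,5d\log\nu]$. Let $t=\sum_j|V(A_j)|-|V(U)|$. Then $|V(U)|\ge ks/2-t/4+s/\log\nu$.
\end{enumerate}
\end{lemma}

\subsection{Derivable sets are separable}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Assume the conclusions of Lemma~\ref{lem:expand}. We show by induction along a derivation that every member is separable and has size at most $s_0=\frac32d\log\nu$. This is clear for sets of size at most one. Let $F=F_1\oplus F_2$, and let $G$ be any member earlier than $F$. We claim that
\begin{equation}\label{eq:claim}
|F|\le s_0,\qquad|V(G)\cap V(F\setminus G)|\le2kd .
\end{equation}
Consider the separable sets $A_1=G$, $A_2=F_1\setminus G$ and $A_3=F_2\setminus(G\cup F_1)$. Define $U,s,t$ as in Lemma~\ref{lem:expand}. Then $F\subseteq U$, $s\le3s_0$, and $|V(G)\cap V(F\setminus G)|\le t$. If $s<d$, then $t\le kd$ and \eqref{eq:claim} holds.

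Suppose $s\ge d$. Let a variable $v$ occur in exactly $n_v\ge1$ of the three sets $A_j$, so that $t=\sum_v(n_v-1)$. Its degree in the first $A_j$ that contains it equals its degree in $G$, $F_1$ or $F_2$, respectively. Unless $v$ is one of the at most $3d$ variables of $\partial G\cup\partial F_1\cup\partial F_2$, this degree is at least $2$. In that case $v$ has degree at least $n_v+1$ in $U$. Summing degrees and applying Lemma~\ref{lem:expand}(2),
\[
ks\ge\sum_v(n_v+1)-3d=t+2|V(U)|-3d\ge ks+\frac t2+\frac{2s}{\log\nu}-3d .
\]
Thus $t\le6d\le2kd$ and $s\le s_0$, which proves \eqref{eq:claim}.

Now let $F'\subseteq F$ with $|F'|\ge2$, and let $G$ be the first member of the derivation with $|G\cap F'|\ge|F'|/3$. Either $G$ is a singleton, or it is the symmetric difference of two members that each contain less than a third of $F'$. In both cases $|G\cap F'|\le\frac23|F'|$, so $G$ comes before $F$. By \eqref{eq:claim}, the partition of $F'$ into $F'\cap G$ and $F'\setminus G$ is as required. So $F$ is separable, and the induction is complete.

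Finally, suppose $F$ is nonempty and derivable with $\partial F=\emptyset$. Then $|V(F)|\le k|F|/2$. If $|F|\le d$, this contradicts Lemma~\ref{lem:expand}(1). Otherwise it contradicts part (2), applied to $(F,\emptyset,\emptyset)$. Lemma~\ref{lem:gs} finishes the proof.
\end{proof}

\subsection{Counting separable sets}\label{sec:count}

\begin{proof}[Proof of Lemma~\ref{lem:expand}]
Let $p=m/\binom nk\le Cc\,d^{1-k}\nu^{-k/2}$. Given multisets of $k$-subsets of total size $s$, the expected number of ways to realize them by disjoint sets of clauses is at most $p^s$. The number of multisets of $s$ $k$-subsets of a fixed set of at most $ks$ variables is at most $(Cs^{k-1})^s$.

For (1), such a set has size $s\ge2$ and at most $ks/2$ variables. The expected number of size $s\le d$ is at most
\[
p^s(Cn/s)^{ks/2}(Cs^{k-1})^s\le\big(Cc\,(s/d)^{k/2-1}\big)^s\le(Cc)^s\,s/d .
\]
For small $c$ these bounds sum to at most $1/(2d)$.

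For (2), let $Z_s$ be the sum of $\nu^{-|V(A)|}$ over all separable multisets $A$ of $s$ $k$-subsets of $[n]$, with $Z_0=1$. We claim that
\begin{equation}\label{eq:Z}
Z_s\le e^d\,(Cd^{k-1})^s\qquad\text{for all }s\ge0 .
\end{equation}
For $s\le d$, this follows by summing over $V(A)$ first, since $\sum_{V\subseteq[n]}\nu^{-|V|}\le e^d$.

To go further we need a gluing estimate. Fix a multiset $A$ of size at most $s$, and let $s'\le s$. Sum over the separable $A'$ of size $s'$ with $|V(A)\cap V(A')|=t$. Then
\begin{equation}\label{eq:glue}
\sum_{A'}\nu^{-|V(A)\cup V(A')|}\le\nu^{-|V(A)|}\,Z_{s'}\binom{ks}t\Big(\frac{ks}d\Big)^t .
\end{equation}
Indeed, separability is invariant under permutations of $[n]$. A random permutation of $V(A')$ meets $V(A)$ in $t$ points with probability at most $\binom{ks}t(ks/n)^t$, and the overlap multiplies the weight by $\nu^t$.

Let $s>d$. Every separable multiset of size $s$ splits into two separable parts, of sizes $s_1,s_2\in[s/3,2s/3]$, that share at most $2kd$ variables. We have $\sum_{t\le2kd}\binom{ks}t\le(ks/d)^{2kd}e^d$. So \eqref{eq:glue} gives
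\[
Z_s\le s\,(ks/d)^{4kd}e^d\max Z_{s_1}Z_{s_2}\le e^{C_0\sqrt{sd}}\max Z_{s_1}Z_{s_2}
\]
for a constant $C_0=C_0(k)$. Since $\sqrt{s_1}+\sqrt{s_2}\ge\frac43\sqrt s$, induction gives
\[
Z_s\le d^{(k-1)s}\exp\big(C_1s-3C_0\sqrt{sd}\big)\qquad\text{for }s\ge d/3,
\]
where $C_1=C_1(k)$ is chosen to cover the base cases $d/3\le s\le d$. This proves \eqref{eq:Z}.

Now fix $s\in[d,5d\log\nu]$. As $\nu$ is large, $ks/d\le\nu^{1/4}$, and so $\sum_t\binom{ks}t(ks/d)^t\nu^{-t/4}\le2^{ks}$. The quantity $t$ in (2) is the overlap of $A_2$ with $A_1$ plus the overlap of $A_3$ with $A_1\cup A_2$. Apply \eqref{eq:glue} twice, use \eqref{eq:Z}, and sum over the sizes of the three sets. This gives
\[
\E\sum_{A_1,A_2,A_3}e^s\nu^{ks/2-|V(U)|-t/4}\le(s+1)^2\,e^s\,(p\nu^{k/2})^s\,4^{ks}\,e^{3d}(Cd^{k-1})^s\le(Cc)^s .
\]
A triple violating (2) contributes more than $1$ to the sum on the left. So (2) fails with probability at most $\sum_{s\ge d}(Cc)^s\le1/(2d)$.
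\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
For (1), solve for $d$ in Theorems~\ref{thm:main} and~\ref{thm:lower}. The degree tends to infinity, so the failure probabilities tend to zero.

For (2), the upper bound is Theorem~\ref{thm:main} together with the trivial bound $m$. For the lower bound, there is a list of $m_0\gtrsim m_d$ supports for which every choice of signs has SoS value $1$. If $d\le c_kn$, this is Theorem~\ref{thm:lower}. Otherwise $m_d\lesssim n$, and we take $\lfloor n/k\rfloor$ disjoint supports. If $m\le m_0$, use $m$ of these supports. If $m>m_0$, distribute the $m$ clauses among them as evenly as possible. The norm is then the sum, over the $m_0$ supports, of the absolute value of the sum of their signs. Its expectation is $\Omega(m_0\sqrt{m/m_0})$.
\end{proof}

\end{document}
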